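\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\numberwithin{equation}{section}

\begin{document}
\title[Prescribed power maps]{Prescribed power maps, the exponents of Bogomolov multipliers and the equation $x^n=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prescribe power maps of finite $p$-groups at a cost in the exponent which does not depend on the number of generators. For every prime $p$, this gives $p$-groups of exponent $q$ whose Bogomolov multipliers have exponent at least $q^{2-o(1)}$. Hence Moravec's conjecture that $\exp B_0(G)$ divides $\exp G$ is false, and the conjectured bound $(\exp G)^2$ for Schur multipliers cannot be replaced by any smaller power. The same construction disproves the conjecture of L\'evai and Pyber on the equation $x^n=1$ in profinite groups, for every $n$ which is not squarefree.
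\end{abstract}

\maketitle

\section{Introduction}

In this article a combinatorial method is applied to exponent problems for finite and profinite groups. The method has a parallel in the work of Cohen, Mikhailov and Wu~\cite{CMW} on Moore spaces. They compute in the Cohen groups, where each generator $x_i$ has an abelian normal closure. In these groups one has the closed formula \cite[Lemma 2.1]{CMW}
\begin{equation}\label{eq:CMW}
(gx_i)^k=g^kx_i^k\prod_{j=1}^{k-1}[x_i,_jg]^{\binom{k}{j+1}}.
\end{equation}
They use it to follow the $p$-powers of $x_1\cdots x_n$ down the derived series, and conclude that a power map becomes trivial after a suitable projection. Our argument runs in the opposite direction. We follow the powers of an element through a few abelian layers, and choose the projection so that what survives is a function given in advance.

We first recall the main problem. Let $G$ be a finite group with Schur multiplier $M(G)=H_2(G;\Z)$. The Bogomolov multiplier $B_0(G)$ consists of the classes in $H^2(G;\Q/\Z)$ which vanish on every abelian subgroup. It is the unramified Brauer group in Noether's problem for $G$~\cite{Bog}, and its exponent divides that of $M(G)$. A conjecture attributed to Schur states that $\exp M(G)$ divides $\exp G$. Bayes, Kautsky and Wamsley~\cite{BKW} found a counterexample of exponent $4$, and Vaughan-Lee~\cite{VL1,VL2} found others, among them groups of exponents $5$ and $9$. All of these satisfy $\exp M(G)=p\exp G$. In the other direction, Moravec~\cite{Mor1} deduced from the solution of the restricted Burnside problem that $\exp M(G)$ is bounded in terms of $\exp G$, and he proposed $(\exp G)^2$ as a bound; see the survey~\cite{Thomas}.

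For the Bogomolov multiplier, Moravec conjectured that the original statement is correct: $\exp B_0(G)$ divides $\exp G$ \cite[Conjecture 1.3]{Mor2}. He proved this for metabelian groups, $4$-Engel groups, groups of exponent $4$ and groups of class at most $5$. Xing and Zheng~\cite{XZ} recently proved it for $p$-groups of class at most $2p-1$. Our main result is that it fails at every prime, by almost a full factor $\exp G$.

\begin{theorem}\label{thm1}
For every prime $p$ and every $r\geq 2$, there is a finite group $G$ of exponent $p^r$ with
$$
\exp B_0(G)\geq p^{\,2r-2-5\log_2 r}.
$$
\end{theorem}

Thus no inequality $\exp B_0(G)\leq C(\exp G)^c$ or $\exp M(G)\leq C(\exp G)^c$ with $c<2$ holds for all finite $p$-groups. We do not decide whether the bound $(\exp G)^2$ is valid. The theorem shows that, if it is, then it is sharp up to a power of $\log\exp G$.

The second problem concerns groups with many elements of a given order. L\'evai and Pyber conjectured that, if the solutions of $x^n=1$ in a profinite group have positive Haar measure, then they contain a coset of an open subgroup \cite{LP}, \cite[Problem 14.53]{Kou}. The cases known to us are $n=2$~\cite{LP} and $n=3$~\cite{AS}. A related question asks whether a finite group must satisfy a law once it does so with probability close enough to $1$~\cite{Dixon}. For the law $x^n=1$, Mann and Mart\'\i nez~\cite{MM} proved this when the number of generators is bounded.

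\begin{theorem}\label{thm2}
Let $p$ be a prime.
\begin{enumerate}
\item[1)] If $p^2$ divides $n$, there are finite $p$-groups in which the proportion of solutions of $x^n=1$ is less than $1$ and arbitrarily close to $1$. There is also a pro-$p$ group in which the solutions have positive measure and contain no open coset.
\item[2)] If $p^3$ divides $n$, this pro-$p$ group can be chosen to be topologically generated by three elements.
\end{enumerate}
\end{theorem}

Several ingredients have earlier sources. Malestein and Putman~\cite{MP} realized polynomials by power maps of quotients of free groups, and Klukowski~\cite{Klu} extended their construction to surface groups. Lemma~\ref{lem:poly} is a version of their results. There the power grows with the degree of the polynomial, and the new point is Proposition~\ref{prop:const}, which removes this dependence. The use of the group algebra of a large elementary abelian group in its proof is in the spirit of the infinitely based varieties of Bryant~\cite{Bry} and Kleiman~\cite{Kle}. Surface relators were already used to produce elements of multipliers in \cite{BKW,VL1}.

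Section~\ref{sec2} contains the combinatorics of power maps modulo $p$, and Section~\ref{sec3} passes to higher powers of $p$. Theorem~\ref{thm1} is proved in Section~\ref{sec4}. Theorem~\ref{thm2} is proved in Section~\ref{sec5}, which depends only on Section~\ref{sec2}.

\section{Combinatorics of power maps}\label{sec2}

Throughout, $p$ is any prime and $[x,y]=x^{-1}y^{-1}xy$. For a group $X$, put $X_{(m)}=X^m[X,X]$ and $\bar X=X/X_{(p)}$, and write $\bar x$ for the class of $x$ in $\bar X$. Free groups are finitely generated. A \emph{surface group} is a group
$$
\langle a_1,b_1,\dots,a_d,b_d\mid [a_1,b_1]\cdots[a_d,b_d]\rangle,\qquad d\geq2.
$$
Both classes are closed under taking subgroups of finite index. Their members have free abelianizations, so homomorphisms to $\Z/m$ lift to $\Z$.

A \emph{cocycle} is a map $\partial$ from $X$ to an $X$-module with $\partial(xy)=\partial x+x\,\partial y$. The additive form of (\ref{eq:CMW}) is
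\begin{equation}\label{eq:norm}
\partial(x^k)=(1+x+\dots+x^{k-1})\,\partial x.
\end{equation}
The augmentation of a group ring is denoted by $\varepsilon$.

Let $q$ be a power of $p$ and let $A$ be an abelian group. We call $f\colon X\to A$ a \emph{$q$-power function} if
$$
f(x)=\psi(x^q)\qquad (x\in X)
$$
for some homomorphism $\psi\colon V\to A$, where $V$ is a subgroup of finite index containing all $q$-th powers. By intersecting the subgroups $V$, we see that sums of $q$-power functions are $q$-power functions. The first lemma turns such functions into finite groups.

\begin{lemma}\label{lem:central}
Let $X$ be finitely generated and let $\psi\colon V\to\Q/\Z$ be as above. Suppose that $x\mapsto\psi(x^q)$ is constant on conjugacy classes. Let $Z\leq V$ be central in $X$, and let $D$ be generated by $Z$ and all $q$-th powers. Then $X$ has a normal subgroup $N\leq\ker\psi$ of finite index such that $DN/N$ is central in $X/N$ and $\psi$ embeds it in $\Q/\Z$.
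\end{lemma}
\begin{proof}
The subgroup $D$ is normal. The restriction $\psi|_D$ is invariant under conjugation, because it is so on the generators. Hence $N_1=D\cap\ker\psi$ is normal in $X$, and $D/N_1$ is central in $X/N_1$. Since $V$ is finitely generated, $\psi(V)$ is finite. So $\ker\psi$ contains a normal subgroup $N_2$ of finite index in $X$. Take $N=N_1N_2$.
\end{proof}

Let $U$ be the group of upper unitriangular matrices of size $q+1$ over $\F_p$. It is generated by the matrices $x_i=1+E_{i,i+1}$, $1\leq i\leq q$. These have order $p$ and abelian normal closures, so $U$ is a quotient of the mod $p$ Cohen group on $q$ generators. Moreover, $x_i$ and $x_j$ commute if $|i-j|\geq2$. For $u\in U$ we have
\begin{equation}\label{eq:corner}
u^q=1+(u-1)^q=1+u_{12}u_{23}\cdots u_{q,q+1}E_{1,q+1}.
\end{equation}

\begin{lemma}\label{lem:poly}
Let $X$ be a free group and $q\geq p$, or a surface group and $q\geq3$. If $P$ is a form of degree $q$ on $\bar X$, then $x\mapsto P(\bar x)\in\F_p$ is a $q$-power function.
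\end{lemma}
\begin{proof}
Suppose that the superdiagonal entries of a homomorphism $X\to U$ are the linear forms $\chi_1,\dots,\chi_q$ on $\bar X$. By (\ref{eq:corner}), $\chi_1\cdots\chi_q$ is a $q$-power function: take for $V$ the preimage of $1+\F_pE_{1,q+1}$, and for $\psi$ the corner entry. This settles the free case.

For a surface group, let $\alpha_j,\beta_j$ be the coordinates dual to $a_j,b_j$. Call a monomial \emph{exceptional} if it has the form $\alpha_j^s\beta_j^t$ with $s,t\geq1$. The factors of any other monomial can be arranged in blocks of equal variables so that the blocks of $\alpha_j$ and $\beta_j$ are never adjacent. To do this, list the $\alpha$'s before the $\beta$'s, with different indices at the junction. Send each generator to the product of the $x_i$ over the positions in its block, and to $1$ if it has no block. The images of $a_j$ and $b_j$ commute, so this defines the required homomorphism.

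For an exceptional monomial, we may assume by symmetry that $j=1$ and $s\geq2$. Put $A'=x_2\cdots x_s$, $A=x_1A'$ and $B=x_{s+1}\cdots x_q$. Since $x_1$ commutes with $B$, we have $[A,B]=[A',B]$. So there is a homomorphism sending $a_1,b_1,a_2,b_2$ to $A,B,B,A'$ and the other generators to $1$. It shows that
$$
\alpha_1(\alpha_1+\beta_2)^{s-1}(\beta_1+\alpha_2)^t
$$
is a $q$-power function. This form is $\alpha_1^s\beta_1^t$ plus monomials which are not exceptional.
\end{proof}

The next identity recovers a group element from its norm by a form of degree $p$, however large the group is. Let $E$ be a finite elementary abelian $p$-group, let $\sigma$ have order $p$, and put $\Lambda=\F_p[E\times\langle\sigma\rangle]$. For $\gamma=\sum_{i=0}^{p-1}\gamma_i\sigma^i$ with $\gamma_i\in\F_p[E]$, define
$$
\Theta(\gamma)=\gamma_1\gamma_0^{p-1}\in\F_p[E].
$$
Write $N_h=1+h+\dots+h^{p-1}$.

\begin{lemma}\label{lem:theta}
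Let $u\in\Lambda$ and $e\in E$. If $h$ generates $\langle e\sigma\rangle$, then $\Theta(N_hu)=\varepsilon(u)e$. If $h\in E$, then $\Theta(N_hu)=0$.
\end{lemma}
\begin{proof}
Put $\gamma=N_hu$. In the first case $e\sigma\gamma=\gamma$, so $\gamma_1=e\gamma_0$. Every coset of $\langle h\rangle$ meets $E$ exactly once, so $\varepsilon(\gamma_0)=\varepsilon(u)$. Since $v^p=\varepsilon(v)$ for all $v\in\F_p[E]$, we get $\Theta(\gamma)=e\gamma_0^p=\varepsilon(u)e$. In the second case each $\gamma_i$ is divisible by $N_h$, and $N_h^2=0$.
\end{proof}

A function $P$ from an $\F_p$-vector space to $\F_p$ is \emph{homogeneous} if $P(cv)=cP(v)$ for all $c\in\F_p$. For any set of lines through $0$, there is a homogeneous function whose support consists of the nonzero vectors on these lines.

\begin{prop}\label{prop:const}
Let $P\colon\bar X\to\F_p$ be any homogeneous function. Then $x\mapsto P(\bar x)$ is a $p^2$-power function if $X$ is free, and a $p^3$-power function if $X$ is a surface group.
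\end{prop}
\begin{proof}
Fix a line $\F_pv$ in $\bar X$. After scaling $v$, there is a standard generator $a$ whose coordinate $\alpha$ satisfies $\alpha(v)=1$. It is enough to treat the function which equals $\alpha$ on $\F_pv$ and vanishes elsewhere.

In the surface case, let $b$ be the generator paired with $a$ in the relator, and let $\beta$ be its coordinate. Let $E\leq\bar X$ be spanned by the generators other than $a$ (and other than $b$, in the surface case). Let $\kappa\colon X\to E\times\langle\sigma\rangle$ be the projection, with $\kappa(a)=\sigma$ and $\kappa(b)=1$. Define a homomorphism
$$
X\longrightarrow\Lambda\rtimes(E\times\langle\sigma\rangle)
$$
by $a\mapsto(1,\sigma)$, and $y\mapsto(0,\kappa(y))$ for the other generators $y$. The surface relation holds, since $b$ goes to the identity and the generators other than $a$ have commuting images. The first component is a cocycle $\partial$ with $\varepsilon\partial=\alpha$. On $Y=X_{(p)}$ it is a homomorphism, so it factors through $\bar Y$.

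Write $\kappa(v)=e\sigma$, and let $c(x)$ be the coefficient of $e$ in $\Theta(\partial(x^p))$. By (\ref{eq:norm}) and Lemma~\ref{lem:theta},
$$
c(x)=\begin{cases}\alpha(\bar x)&\text{if }\kappa(x)\in\langle e\sigma\rangle,\\ 0&\text{otherwise.}\end{cases}
$$
By construction, $c(x)$ is a form of degree $p$ in the class of $x^p$ in $\bar Y$. In the free case $c$ is the required function, and we apply Lemma~\ref{lem:poly} to $Y$ with $q=p$.

In the surface case the required function is
$$
c\cdot\bigl(\alpha^{p-1}-(\beta-\beta(v)\alpha)^{p-1}\bigr)\cdot\alpha^{(p-1)^2}.
$$
Here $\alpha(\bar x)$ and $\beta(\bar x)$ are linear forms in the class of $x^p$ in $\bar Y$: lift them to homomorphisms $X\to\Z$, restrict to $Y$ and divide by $p$. So the displayed function is a form of degree $p^2$ in this class. Apply Lemma~\ref{lem:poly} to $Y$ with $q=p^2$.
\end{proof}

\section{Piecewise linear functions on surface groups}\label{sec3}

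In this section $K\geq p$ is a power of $p$ and $Q=(\Z/K)^2$. Our goal is to glue different homomorphisms modulo $K$ into one power function. For $x\in Q$ and a function $w$ on $Q$, put
$$
A_xw(y)=\frac1K\sum_{i=0}^{K-1}w(y+ix).
$$
We say that $x=(x_1,x_2)$ is \emph{horizontal} if $p\nmid x_1$ and $p\mid x_2$, and \emph{vertical} if $p\mid x_1$ and $p\nmid x_2$.

\begin{lemma}\label{lem:w}
There is a function $w\colon Q\to\Z$ such that $A_xw$ is integer valued for all $x$, $A_xw\equiv1\pmod K$ for horizontal $x$, and $A_xw=0$ for vertical $x$.
\end{lemma}
\begin{proof}
The complex characters of $Q$ are $\xi_{s,t}(y)=\exp(2\pi i(sy_1+ty_2)/K)$ with $s,t\in\Z/K$. The operator $A_x$ fixes $\xi$ if $\xi(x)=1$ and annihilates it otherwise. Let $\mathcal A$ consist of those $\xi_{s,t}$ for which $s$ has larger additive order than $t$. Let $\mathcal B$ consist of the other nontrivial characters. Then $\xi(x)\neq1$ if $\xi\in\mathcal A$ and $x$ is horizontal, and also if $\xi\in\mathcal B$ and $x$ is vertical.

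Put $w=-\sum_{\xi\in\mathcal B}\xi$. For every $x$, including $x=0$, the function $-A_xw$ is the sum of a Galois stable set of characters. So it is integer valued, and it is zero for vertical $x$. If $\delta$ is the indicator function of $0$, then
$$
w=1+\sum_{\xi\in\mathcal A}\xi-K^2\delta.
$$
For horizontal $x$ this gives $A_xw=1-K^2A_x\delta$, and $KA_x\delta$ is integer valued.
\end{proof}

For a surface group $Y$, we regard cup products of classes of degree one as numbers, by evaluating them on the fundamental class. Restriction to a subgroup of index $m$ multiplies them by $m$.

\begin{lemma}\label{lem:cocycle}
Let $Y$ be a surface group, and let $\kappa=(\kappa_1,\kappa_2)\colon Y\to Q$ and $\lambda\colon Y\to\Z$ be homomorphisms with $\lambda\cup\kappa_1=\lambda\cup\kappa_2=0$ in $\Z/K$. Then there is a cocycle $\partial\colon Y\to\Z[Q]$ with $\varepsilon\partial=\lambda$, where $Y$ acts through $\kappa$.
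\end{lemma}
\begin{proof}
Let $Q_0$ and $Y_0$ be the image and the kernel of $\kappa$. Poincar\'e duality and Shapiro's lemma identify $\varepsilon_*\colon H^1(Y;\Z[Q_0])\to H^1(Y;\Z)$ with the map $H_1(Y_0)\to H_1(Y)$ induced by inclusion. Since $Q$ is abelian, the image of the latter is the kernel of $\kappa\colon H_1(Y)\to Q$. The value of $\kappa_i$ on the Poincar\'e dual of $\lambda$ is $\pm\lambda\cup\kappa_i=0$. Hence $\lambda$ lies in the image of $\varepsilon_*$.
\end{proof}

\begin{prop}\label{prop:pl}
Let $R$ be a surface group with $|\bar R|\geq p^2K$. For each line $L\subseteq\bar R$, let $F_L\colon R\to\Z$ be a homomorphism. Then there is a $p^4K$-power function $\varphi\colon R\to\Z$ such that
\begin{align}
\varphi(x)&\equiv0\pmod K&&\text{for all }x\in R,\label{eq:pl1}\\
\varphi(x)&\equiv KF_L(x)\pmod{K^2}&&\text{if }0\neq\bar x\in L.\label{eq:pl2}
\end{align}
\end{prop}
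\begin{proof}
Fix $L$. We construct a $p^4K$-power function $\varphi_L$ which satisfies (\ref{eq:pl1}), satisfies (\ref{eq:pl2}) for this line, and vanishes when $\bar x\notin L$. Then $\varphi=\sum_L\varphi_L$ has the required properties.

Choose homogeneous functions $P_1,P_2$ on $\bar R$ with supports $L\setminus0$ and $\bar R\setminus L$, respectively. By Proposition~\ref{prop:const}, there are a subgroup $V$ of finite index containing all $p^3$-th powers, and homomorphisms $\psi_1,\psi_2\colon V\to\Z$, with
$$
\psi_i(x^{p^3})\equiv P_i(\bar x)\pmod p.
$$
We may assume that $V\leq R_{(p^3)}$. Then $\psi_0=F_L/p^3$ is also integer valued on $V$.

On $Y=V_{(p)}$ we have the integer valued homomorphisms $\lambda=\psi_0/p$ and $\kappa_i=\psi_i/p$, and
$$
\lambda\cup\kappa_i=p^{-2}[V:Y]\,(\psi_0\cup\psi_i).
$$
This number is divisible by $K$, because $[V:Y]=|\bar V|\geq|\bar R|\geq p^2K$. Let $\kappa\colon Y\to Q$ be the reduction of $(\kappa_1,\kappa_2)$, and let $\partial$ be the cocycle given by Lemma~\ref{lem:cocycle}. Extend the function $w$ of Lemma~\ref{lem:w} linearly to $\Z[Q]$. Then $w\circ\partial$ is a homomorphism on $\ker\kappa$.

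For $x\in R$ put $y=x^{p^4}$. Then $y\in Y$ and $y^K\in\ker\kappa$. By (\ref{eq:norm}),
$$
\varphi_L(x):=w(\partial(y^K))=K\cdot(A_{\kappa(y)}w)(\partial y).
$$
Now $\varepsilon\partial y=F_L(x)$ and $\kappa(y)\equiv(P_1(\bar x),P_2(\bar x))\pmod p$. So $\kappa(y)$ is horizontal if $0\neq\bar x\in L$, and vertical if $\bar x\notin L$. The three properties of $\varphi_L$ follow from Lemma~\ref{lem:w}.
\end{proof}

\section{Applications to the Bogomolov multipliers}\label{sec4}

Theorem~\ref{thm1} will be obtained by iterating the following statement. It roughly squares the exponent of a group, and multiplies the order of a class in the multiplier by the whole of the new exponent.

\begin{theorem}\label{thm:step}
Let $H$ be a finite group of exponent dividing $K$, where $K\geq p$ is a power of $p$. Suppose that $M(H)$ has an element of order $n$. Let $q\geq p^4K^2$ be a power of $p$. Then there is a finite group $G$ of exponent dividing $q$ such that $M(G)$ has an element of order $qn$.
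\end{theorem}

We begin with some preparation, using the following standard facts~\cite{Karp}. For a central subgroup $Z$ of a finite group $\tilde H$, the group $Z\cap[\tilde H,\tilde H]$ is a quotient of $M(\tilde H/Z)$. Every finite group has a central extension for which this quotient is the whole multiplier. Cyclic and generalized quaternion groups have trivial multipliers, and they are the only nontrivial finite $p$-groups with a unique subgroup of order $p$.

Choose a finite central extension $Z\to\tilde H\to H$ and an element $z_0\in Z\cap[\tilde H,\tilde H]$ of order $n$. Choose a homomorphism $\iota\colon Z\to\Q/\Z$ with $\iota(z_0)=1/n$. We multiply $H$ and $\tilde H$ by a large elementary abelian $p$-group, so that
\begin{equation}\label{eq:large}
\text{the centre of $H$ contains $(\Z/p)^3$,\quad and\quad $|H|\geq2Kqn$.}
\end{equation}
Write $z_0$ as a product of $d\geq2$ commutators. By adding factors $[h,1]$, we may assume that their entries generate $\tilde H$. We obtain an epimorphism onto $\tilde H$ from
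$$
\Gamma=\langle a_1,b_1,\dots,a_d,b_d,z\mid z\text{ central},\ [a_1,b_1]\cdots[a_d,b_d]=z\rangle,
$$
which sends $z$ to $z_0$. The surface group $S=\Gamma/\langle z\rangle$ maps onto $H$. Let $R$ be the kernel of this map.

For a subgroup $V$ of finite index in $S$, let $\Gamma_V$ be its preimage in $\Gamma$. It is the fundamental group of a circle bundle with Euler number $\pm[S:V]$ over a closed orientable surface. Hence
\begin{equation}\label{eq:ab}
\Gamma_V/[\Gamma_V,\Gamma_V]\cong\Z^{k}\oplus\Z/[S:V]
\end{equation}
for some $k$, where $z$ generates the second summand.

The group $H$ acts on $\bar R$ by conjugation. For $g\in S\setminus R$, let $\ell(g)$ be the order of $gR$ in $H$, and let $\gamma(g)\in\bar R$ be the class of $g^{\ell(g)}$.

\begin{lemma}\label{lem:stab}
The class $\gamma(g)$ is nonzero, and its stabilizer in $H$ is cyclic or generalized quaternion.
\end{lemma}
\begin{proof}
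Put $h=g^{\ell(g)/p}$. Then $hR$ has order $p$ and $\gamma(g)$ is the class of $h^p$. We claim that if $E=\langle hR,kR\rangle\cong(\Z/p)^2$, then $k$ moves $\gamma(g)$.

By (\ref{eq:large}), $E$ lies in a subgroup $E\times\Z/p$ of $H$. Let $Y$ and $Y^+$ be the preimages of $E$ and $E\times\Z/p$ in $S$. Let $\kappa_1,\kappa_2\colon Y^+\to\Z/p$ be the coordinates of $E$ dual to $hR$ and $kR$, and let $\lambda\colon Y^+\to\Z$ lift $\kappa_1$. Since $[Y^+:Y]=p$, the products $\lambda\cup\kappa_i$ vanish on $Y$. Lemma~\ref{lem:cocycle}, reduced modulo $p$, gives a cocycle $\partial\colon Y\to\F_p[E]$ with $\varepsilon\partial h=1$. In particular, $\partial h$ is a unit. On $R$ the cocycle induces an $E$-equivariant homomorphism $\bar R\to\F_p[E]$, which sends $\gamma(g)$ to $N_h\partial h$. As $(k-1)N_h\neq0$ in $\F_p[E]$, the claim follows.

Such a subgroup $E$ exists by (\ref{eq:large}), so $\gamma(g)\neq0$. The stabilizer $W$ of $\gamma(g)$ contains $hR$. Suppose that $W$ has a second subgroup of order $p$. Then it has one which commutes with $hR$: take any, if $hR$ is central in $W$, and a central one otherwise. This contradicts the claim.
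\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
We construct a class function on $\Gamma$, and then show that it is a $q$-power function.

Let $\lambda$ be the composite $\Gamma_R\to Z\xrightarrow{\iota}\Q/\Z$. It is invariant under conjugation by $\Gamma$, and $\lambda(z)=1/n$. For $g\in\Gamma\setminus\Gamma_R$, define $\ell(g)$ and $\gamma(g)$ through the image of $g$ in $S$, and let $L(g)=\F_p\gamma(g)$. Let $\mathcal L$ be the set of these lines. For $L\in\mathcal L$, let $H_L\leq H$ and $\Gamma_L\leq\Gamma$ be its stabilizers. A $p$-group which preserves a line fixes it pointwise. So Lemma~\ref{lem:stab} gives
$$
M(H_L)=0\qquad\text{and}\qquad|H_L|\leq2K.
$$
It follows that $Z$ embeds in the abelianization of the preimage of $H_L$ in $\tilde H$. Therefore $\lambda$ extends to a homomorphism $f_L\colon\Gamma_L\to\Q/\Z$.

Choose $f_L$ for one line in each orbit, and define the others by
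$$
f_{xL}(xgx^{-1})=f_L(g)\qquad(x\in\Gamma,\ g\in\Gamma_L).
$$
This is consistent, because $f_L$ is invariant under conjugation by $\Gamma_L$. An element $g\notin\Gamma_R$ commutes with $g^{\ell(g)}$, so it lies in $\Gamma_{L(g)}$. We put
$$
f(g)=\begin{cases}\lambda(g)&\text{if }g\in\Gamma_R,\\ f_{L(g)}(g)&\text{otherwise.}\end{cases}
$$
Since $L(xgx^{-1})=xL(g)$, the function $f$ is constant on conjugacy classes.

By (\ref{eq:large}), the indices of $\Gamma_R$ and $\Gamma_L$ in $\Gamma$ are divisible by $qn$. So (\ref{eq:ab}) provides homomorphisms $\theta\colon\Gamma_R\to\Q/\Z$ and $\theta_L\colon\Gamma_L\to\Q/\Z$ with
$$
q\theta=\lambda,\qquad q\theta_L=f_L,\qquad\theta(z)=\theta_L(z)=\frac1{qn}.
$$
On $\Gamma_R$ the difference $\theta_L-\theta$ vanishes on $z$ and is annihilated by $q$. Hence it equals $F_L/q$ modulo $\Z$ for some $F_L\in\Hom(R,\Z)$. For $g\notin\Gamma_R$, with $L=L(g)$ and $\ell=\ell(g)$, we get
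\begin{equation}\label{eq:f}
f(g)=\theta_L(g^q)=\theta(g^q)+\frac{F_L(g^\ell)}{\ell}\quad\text{in }\Q/\Z.
\end{equation}

Put $F_L=0$ for $L\notin\mathcal L$. The genus of $R$ exceeds $|H|$, so Proposition~\ref{prop:pl} applies. Write the resulting function as $\varphi(x)=\psi(x^{p^4K})$, where $\psi\colon V\to\Z$ and $V\leq R$. Define the homomorphism
$$
\Psi=\theta+\frac{p^4}{q}\,\psi\colon\Gamma_V\longrightarrow\Q/\Z.
$$
Let $g\in\Gamma$ have order $\ell$ modulo $\Gamma_R$. Since $\ell$ divides $K$, the number $p^4K\ell$ divides $q$. Hence $g^q\in\Gamma_V$ and
$$
\Psi(g^q)=\theta(g^q)+\frac{\varphi(g^\ell)}{K\ell}.
$$
If $\ell=1$, the last term is an integer by (\ref{eq:pl1}), and $\theta(g^q)=\lambda(g)$. If $\ell>1$, the last term is congruent to $F_{L(g)}(g^\ell)/\ell$ modulo $\Z$, by (\ref{eq:pl2}) and because $\ell$ divides $K$. In view of (\ref{eq:f}), we have proved that
$$
\Psi(g^q)=f(g)\quad\text{for all }g\in\Gamma,\qquad\text{and}\qquad\Psi(z)=\frac1{qn}.
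$$

Apply Lemma~\ref{lem:central} to $\Psi$ and the central subgroup $\langle z\rangle$. The finite group $G=\Gamma/DN$ has exponent dividing $q$, and $\Gamma/N$ is a central extension of $G$ by $DN/N$. The image of $z$ in $DN/N$ has order $qn$ and is a product of commutators. Hence $M(G)$ has an element of order $qn$.
\end{proof}

One more layer makes a class vanish on all abelian subgroups.

\begin{prop}\label{prop:B0}
Let $H$, $K$ and $n$ be as in Theorem~\ref{thm:step}. Then there is a finite group $G$ of exponent dividing $pK$ such that $B_0(G)$ has an element of order $n$.
\end{prop}
\begin{proof}
Keep the notation above, and put $G=S/R_{(p)}$. This is an extension of $H$ by $\bar R$, so its exponent divides $pK$. Let $\omega\in H^2(H;\Q/\Z)$ be the image under $\iota$ of the class of $\tilde H$. Its pullback to $S$ takes the value $\pm\iota(z_0)=\pm1/n$ on the fundamental class. So the order of its pullback $\omega_G$ to $G$ is divisible by $n$.

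Let $A\leq G$ be abelian. If $A$ maps trivially to $H$, then $\omega_G$ vanishes on $A$. Otherwise $A$ contains the image of some $g\in S\setminus R$, and so it centralizes $\gamma(g)$. Thus $A$ maps into the stabilizer $W$ of $\gamma(g)$, and $H^2(W;\Q/\Z)=0$ by Lemma~\ref{lem:stab}. Hence $\omega_G\in B_0(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\mu(r)$ be the supremum of the integers $m$ such that some finite group of exponent dividing $p^r$ has an element of order $p^m$ in its Schur multiplier. We claim that
\begin{equation}\label{eq:mu}
\mu(r)\geq2r-5\log_2(r+1)\qquad(r\geq1).
\end{equation}
The group $(\Z/p^r)^2$ shows that $\mu(r)\geq r$, which suffices for $r\leq5$. For $r\geq6$, put $s=\lfloor(r-4)/2\rfloor$. Then $s\geq1$, $2s\geq r-5$ and $s+1\leq(r+1)/2$. Theorem~\ref{thm:step} with $K=p^s$ and $q=p^r$ gives, by induction,
$$
\mu(r)\geq r+\mu(s)\geq r+(r-5)-5\log_2\frac{r+1}2=2r-5\log_2(r+1).
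$$
Now apply (\ref{eq:mu}) to $r-1$ and use Proposition~\ref{prop:B0}. We obtain a group $G$ of exponent dividing $p^r$ with the stated bound for $B_0(G)$. Inflation embeds $B_0(G)$ in $B_0(G\times\Z/p^r)$, so the exponent can be made exactly $p^r$.
\end{proof}

\noindent\textbf{Note.} The recursion gives $\mu(8)\geq8+\mu(2)\geq10$. So, for every $p$, Moravec's conjecture already fails for a group of exponent $p^9$.

\section{Applications to the equation $x^n=1$}\label{sec5}

For free groups, Section~\ref{sec2} has the following consequence.

\begin{cor}\label{cor:sol}
Let $q\geq p^2$ be a power of $p$, let $I$ be a finite set, and let $P\colon\F_p^I\to\F_p$ be homogeneous. Then there are a finite $p$-group $G$ and an epimorphism $\pi\colon G\to\F_p^I$ such that $g^q=1$ if and only if $P(\pi g)=0$.
\end{cor}
\begin{proof}
Let $X$ be the free group on $I$. By Proposition~\ref{prop:const}, $P(\bar x)\equiv\psi(x^{p^2})\pmod p$ for some $\psi\colon V\to\Z$. Put $m=q/p^2$, and replace $V$ by $\psi^{-1}(m\Z)$ and $\psi$ by $\psi/m$. This shows that $P(\bar x)$ is a $q$-power function with values in $\F_p\subset\Q/\Z$. It is constant on conjugacy classes. Take $N$ from Lemma~\ref{lem:central} with $Z=1$, and put $G=X/(N\cap X_{(p)})$.
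\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
In a pro-$p$ group, the equation $x^n=1$ depends only on the $p$-part of $n$. So we assume that $n$ is a power of $p$.

1) Apply Corollary~\ref{cor:sol} with $q=n$, $|I|=m$ and a nonzero function $P$ supported on one line. In the resulting group $G_m$, the proportion of solutions is $1-(p-1)p^{-m}$. In $\prod_{m\geq2}G_m$ the solutions have measure $\prod_{m\geq2}(1-(p-1)p^{-m})>0$. Every nonempty open set contains a non-solution, because a basic open set restricts only finitely many coordinates.

2) Let $\zeta$ be a primitive $p$-th root of unity and let $T=\Z[\zeta]$. Let $D=T\rtimes\langle\zeta\rangle$ be the group of affine maps $x\mapsto\zeta^jx+t$ of $T$. It has two generators. Its pro-$p$ completion is $\hat D=\hat T\rtimes\langle\zeta\rangle$, where $\hat T=\Z_p[\zeta]$, and all elements of $\hat D\setminus\hat T$ have order $p$. The group $\hat D$ acts on the set $I_i=T/p^iT$, whose size is $m_i=p^{i(p-1)}$. Choose $i_0\geq1$ with
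\begin{equation}\label{eq:sum}
\sum_{i\geq i_0}m_i\,(pm_i)^i\,p^{-m_i/p}<\frac12.
\end{equation}
Let $P_i$ be a homogeneous function on $\F_p^{I_i}$ whose support consists of the nonzero vectors with at most $i$ nonzero coordinates. There are at most $(pm_i)^i$ such vectors. Let $\pi\colon G_i\to\F_p^{I_i}$ be given by Corollary~\ref{cor:sol} with $q=n/p$. For $x\in I_i$, choose $y_x\in G_i$ which maps to the basis vector $e_x$.

We work in the pro-$p$ group $\bigl(\prod_{i\geq i_0}G_i^{I_i}\bigr)\rtimes\hat D$. For $c\in D$, let $u_c$ be the element of the product with components $u_c(x)=y_{cx}$. These elements are the conjugates of $u_1$ under $D$. Let $B$ be the closed subgroup which they generate. Then $G=B\rtimes\hat D$ is topologically generated by three elements.

Let $g=bd$ with $b\in B$ and $d\in\hat D\setminus\hat T$. Then $g^p\in B$, and the image under $\pi$ of its component at $x\in I_i$ is
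$$
v_{i,x}(b)=\sum_{j=0}^{p-1}\pi b(d^jx).
$$
Hence $g^n=1$ if and only if $P_i(v_{i,x}(b))=0$ for all $i$ and $x$.

Fix $d$. Each $v_{i,x}$ is a continuous homomorphism $B\to\F_p^{I_i}$, which is zero if $dx=x$. If $dx\neq x$, its image contains the vectors $v_{i,x}(u_t)$ for $t\in T$. These have supports of size $p$ which together cover $I_i$, so the image has dimension at least $m_i/p$. Therefore the set of $b$ with $P_i(v_{i,x}(b))\neq0$ has measure at most $(pm_i)^ip^{-m_i/p}$. By (\ref{eq:sum}), the solutions of $g^n=1$ have measure at least $\frac12(1-\frac1p)$ in $G$.

Suppose that a nonempty open set $O$ consists of solutions. Elements of infinite order are dense in the open subgroup $B\rtimes\hat T$, so $O$ does not meet this subgroup. Hence $O$ contains an element $bd$, where $d\in D\setminus T$ and $b$ is a finite product of elements $u_c^{\pm1}$. Let $\beta\in\F_p[D]$ be the corresponding sum of the elements $\pm c$. Then
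$$
v_{i,x}(b)=\beta N_d\,e_x.
$$
If $t\in D$ is a nontrivial translation by a sufficiently high power of $p$, then $u_tu_1^{-1}bd$ also lies in $O$. This change adds the nonzero element $(t-1)N_d$ to $\beta N_d$. So we may assume that $\beta N_d\neq0$.

Two different affine maps agree in at most one point. So there is $x\in T$ whose images under the elements in the support of $\beta N_d$ are distinct. For large $i$ these images remain distinct in $I_i$, and their number is at most $i$. Then $P_i(v_{i,x}(b))\neq0$, so $(bd)^n\neq1$. This is a contradiction.
\end{proof}

\noindent\textbf{Note.} For $n=4$, the first assertion can be checked by hand. Let $D_8<D_{16}$ be the dihedral groups of orders $8$ and $16$, and let $E$ be an elementary abelian $2$-group. In $D_{16}\wr E$, take the subgroup of elements whose base coordinates all lie in one coset of $D_8$. Factor out the elements of $Z(D_{16})^E$ whose coordinates have product $1$. If an element has a nontrivial image in $E$, the coordinates of its fourth power are central and equal in pairs, so it satisfies $x^4=1$. On the other hand, a base element with one coordinate of order $8$, and reflections outside $D_8$ as its other coordinates, has order $8$. Our construction does not apply to squarefree $n$.

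\end{document}
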